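\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\IA}{\mathrm{IA}(3)}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Yc}{\mathcal{Y}}

\title{Spectral gap of scl in $\Out(F_n)$ relative to transvections}
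\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To an outer automorphism $\phi$ of the free group $F_n$ we attach a formal sum $\ell(\phi)$ of its attracting laminations, in which a lamination cancels against its dual. We prove that $\scl(\phi)\ge C_n>0$ whenever $\ell(\phi)\neq0$. If $\ell(\phi)=0$, then $\scl(\phi)=0$, except possibly when a power of $\phi$ preserves a free factor of rank $n-1$. Relative to the subgroup of transvections there is no exception, so $\Out(F_n)$ has a relative spectral gap. In a subgroup of finite index, scl is uniformly positive on all exponentially growing elements.

The main step concerns the free splitting complex: two loxodromic elements whose axes overlap for sufficiently many periods, the number depending only on $n$, have the same endpoints. In particular, every loxodromic element is WWPD.
\end{abstract}

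\maketitle

\section{Introduction}

The \emph{commutator length} $\cl_G(g)$ of $g\in[G,G]$ is the least number of commutators with product $g$. Its \emph{stable commutator length} is
$$\scl_G(g)=\lim_{k\to\infty}\cl_G(g^k)/k,$$
and homogeneity extends this to all elements with a power in $[G,G]$. The group has a \emph{spectral gap} if the positive values of $\scl_G$ are bounded away from zero.

Gaps are known for free groups \cite{DH91}, hyperbolic groups \cite{CF10}, mapping class groups \cite{BBF16} and right-angled Artin groups \cite{Heu19}. Chen and Heuer \cite{CH19} added $3$-manifold groups and many graphs of groups. For the latter their gap holds for $\scl_{(G,H)}$, the version of scl in which chains in a subgroup $H$, or in a family of subgroups, cost nothing.

This article treats $\Out(F_n)$, a conspicuous absence from the list. A fully irreducible element has positive scl unless one of its powers is conjugate to its own inverse, by the WPD property \cite{BF14a,BF02}. That argument gives no uniform bound, and it does not apply to reducible elements.

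Each $\phi\in\Out(F_n)$ has a finite set $\Lc(\phi)$ of attracting laminations, which is empty exactly when $\phi$ grows polynomially. An attracting lamination $\Lambda$ has a dual $\Lambda^*$, the corresponding repelling lamination. It also has a surjective homomorphism $\PF_\Lambda\colon\Stab(\Lambda)\to\Z$, a normalized logarithm of the stretch factor; see Subsection \ref{subsec: lam}. Let $V(F_n)$ be the real vector space with a generator $[\Lambda]$ for each attracting lamination of each element, and with relations
$$[\theta\Lambda]=[\Lambda]\quad(\theta\in\Out(F_n)),\qquad[\Lambda^*]=-[\Lambda].$$
The \emph{lamination chain} of $\phi$ is
$$\ell(\phi)=\frac1m\sum_{\Lambda\in\Lc(\phi)}\PF_\Lambda(\phi^m)\,[\Lambda]\in V(F_n),$$
where $m\ge1$ is such that $\phi^m$ fixes each member of $\Lc(\phi)$. Let $P_n\cong F_{n-1}$ be the group of \emph{transvections} $x_n\mapsto x_nw$, where $w\in\langle x_1,\dots,x_{n-1}\rangle$ and the other generators are fixed.

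\begin{theorem}\label{theorem: gap}
For each $n\ge3$ there is $C_n>0$ such that the following hold for every $\phi\in G=\Out(F_n)$.
\begin{enumerate}
\item If $\ell(\phi)\ne0$, then $\scl_G(\phi)\ge\scl_{(G,P_n)}(\phi)\ge C_n$.
\item If $\ell(\phi)=0$, then $\scl_{(G,P_n)}(\phi)=0$.
\item If $\ell(\phi)=0$, and either $\phi$ has no periodic conjugacy class of free factors of rank $n-1$ or $\phi$ comes from $\Aut(F_{n-2})$, then $\scl_G(\phi)=0$.
\end{enumerate}
\end{theorem}

Thus $(\Out(F_n),P_n)$ has a spectral gap, and the kernel of $\ell$ describes exactly where relative scl vanishes. The same is true of scl itself outside one family of elements. This is the analog of the theorem of Bestvina--Bromberg--Fujiwara \cite{BBF16} for mapping class groups. We do not obtain an absolute gap on the whole group: the elements with $\ell(\phi)=0$ that virtually preserve a free factor of corank one remain open.

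On a subgroup of finite index no cancellation occurs.

\begin{theorem}\label{theorem: finite index}
For each $n\ge3$ there are a finite index subgroup $G_0\le\Out(F_n)$ and $C_n'>0$ such that $\scl_{G_0}(\phi)\ge C'_n$ for every exponentially growing $\phi\in G_0$.
\end{theorem}

\subsection{Axes in the free splitting complex}
Uniform gaps usually come from acylindrical actions. The natural space here is the free splitting complex $\Sc$, which is hyperbolic \cite{HM13}. However, the action on $\Sc$ is not acylindrical, and some loxodromic elements are not WPD \cite{HM19}. We prove a substitute. Write $\tau(\phi)$ for the stable translation length on $\Sc$.

\begin{theorem}\label{theorem: overlap}
For all $n\ge2$ and $R\ge0$ there is $N$ with the following property. Let $\phi,\psi\in\Out(F_n)$ be loxodromic on $\Sc$. If their axes stay within distance $R$ of each other for length at least $N(\tau(\phi)+\tau(\psi))$, then they have the same pair of fixed points in $\partial\Sc$.
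\end{theorem}

Taking $\psi$ conjugate to $\phi$ shows that every loxodromic element has the WWPD property of \cite{BBF16}. Handel and Mosher \cite{HM15} proved WWPD for the action of a subgroup preserving a free factor system, when $\phi$ is irreducible relative to that system and trivial on its components.

\subsection{Method}
The iterated images of edges under a train track map for $\phi$ are called tiles. We measure a splitting by the size of the smallest tiles that it is forced to cut. An element that almost fixes a long piece of the axis then almost preserves the set of subpaths of tiles. If it has bounded orbits, a pigeonhole argument at the junctions between tiles shows that it fixes the ends of the axis exactly. A determinant argument shows that suitable commutators do have bounded orbits. This proves Theorem \ref{theorem: overlap}.

We next show that a homogeneous quasimorphism vanishing on $P_n$ is a linear function of $\ell$. The lower bounds then follow the plan of \cite{CF10,BBF16}, with the subfactor projections of Bestvina--Feighn \cite{BF14b} in place of subsurface projections.

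\subsection*{Organization of the paper}
Section \ref{sec: background} states the results we quote. Theorem \ref{theorem: overlap} is proved in Section \ref{sec: overlap}. Section \ref{sec: values} expresses quasimorphisms in terms of $\ell$, and Section \ref{sec: gap} proves Theorems \ref{theorem: gap} and \ref{theorem: finite index}.

\section{Background}\label{sec: background}
Throughout, $F$ is free of rank $n\ge2$. Unless stated otherwise, \emph{bounded} means bounded in terms of $n$, and of $R$ when such a parameter is present. The letter $c$ denotes a bounded constant, which may grow from line to line. An \emph{axis} of a loxodromic isometry is a uniform quasigeodesic joining its fixed points.

\subsection{Quasimorphisms and Bavard's duality}
Bavard's duality \cite{Bav91} states that $\scl_G(g)=\sup_q|q(g)|/2D(q)$, where $q$ ranges over homogeneous quasimorphisms and $D(q)$ is the defect. Restricting to those $q$ that vanish on $H$ gives $\scl_{(G,H)}$ \cite[Section 2.3]{CH19}.

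A homogeneous quasimorphism vanishing on a normal subgroup descends to the quotient. If $q_0$ is a homogeneous quasimorphism on a normal subgroup $G_0$ of index $d$, its \emph{transfer} is a homogeneous quasimorphism on $G$ of defect at most $2dD(q_0)$, equal on $G_0$ to $\sum_{t\in G/G_0}q_0(t\cdot t^{-1})$.

\begin{lemma}[Fujiwara]\label{lemma: counting}
For each $\delta$ there are $D,R,L$ with the following property. Let $G$ act on a $\delta$-hyperbolic graph, let $x$ lie on the axis of a loxodromic $g$, and let $w=[x,g^Mx]$ have length at least $L$. Then there is a homogeneous quasimorphism $q$ of defect at most $D$, vanishing on elements with bounded orbits, such that:
\begin{enumerate}
\item if $g'$ is loxodromic and $q(g')>0$ (resp.\ $<0$), then a translate of $w$ runs forwards (resp.\ backwards) within distance $R$ of the axis of $g'$;
\item $q(g)\ge1/M$, unless a translate of $w$ runs backwards within distance $R$ of the axis of $g$.
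\end{enumerate}
\end{lemma}
\begin{proof}
Set $c_w(y,z)=d(y,z)-\inf_p(|p|-W|p|_w)$, where $p$ ranges over paths from $y$ to $z$ and $|p|_w$ counts nonoverlapping translates of $w$. If $|w|\ge2W$, then minimizing paths are $(2,4W)$-quasigeodesics, and $c_w-c_{\bar w}$ defines a quasimorphism with defect bounded in terms of $\delta$ and $W$ \cite[Section 3]{Fuj98}. Its homogenization satisfies (1). For $W=W(\delta)$ large, concatenating translates of $w$ gives $c_w(x,g^{Mk}x)\ge k$, which proves (2).
\end{proof}

\subsection{Free splittings and folding paths}
A \emph{splitting} is a minimal action of $F$ on a simplicial tree, not a point, with trivial edge stabilizers. We suppress vertices of valence two, so there are at most $3n$ orbits of edges. A splitting with a free action is a \emph{marked graph}. The graph $\Sc=\Sc(F)$ has the splittings as vertices and the collapse maps as edges. If a free factor $A$ is not elliptic in $S$, then $S|A\in\Sc(A)$ denotes its minimal subtree. A collapse restricts to a collapse or an isomorphism.

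A \emph{folding map} $\pi\colon Z\to S$ of metric splittings is an equivariant map that is isometric on edges and has at least two gates at each vertex. A segment is \emph{legal} if $\pi$ is injective on it. Let $\vol(Z)$ be the total length of $Z/F$. \emph{Bounded backtracking} says that $\pi([y,z])$ lies within $\vol(Z)$ of $[\pi y,\pi z]$. See \cite[Lemma 3.1]{BFH97}; nontrivial vertex groups are handled by blowing them up to graphs of tiny volume.

The \emph{Skora path} of $\pi$ consists of the splittings $Z_t=Z/{\sim_t}$, where $y\sim_tz$ if $\pi y=\pi z$ and $\pi([y,z])$ lies in the closed $t$-ball about $\pi y$ \cite[Section 3]{GL07}. It is a folding path from $Z$ to $S$, and the induced maps $Z_t\to S$ are folding maps.

\begin{thm}[\cite{HM13,BF14b,Hor16}]\label{thm: hyperbolic}
The graph $\Sc$ is hyperbolic, and folding paths are uniform unparametrized quasigeodesics. The same holds for the subgraph $\Sc_\Ec$ of splittings in which a given free factor system $\Ec$ is elliptic, with its own path metric.
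\end{thm}

Up to bounded distance, any two vertices of $\Sc_\Ec$ are joined by a folding path in $\Sc_\Ec$. Hence geodesics of $\Sc_\Ec$ are uniform unparametrized quasigeodesics of $\Sc$.

\subsection{Laminations}\label{subsec: lam}
We refer to \cite[Section 3]{BFH00}. The set $\Lc(\phi)$ has bounded size. The \emph{support} of $\Lambda$ is the smallest free factor carrying it, up to conjugacy, and $\Lambda$ \emph{fills} if its support is $F$. For $\theta\in\Stab(\Lambda)$ we have $\PF_\Lambda(\theta)>0$ exactly when $\Lambda\in\Lc(\theta)$. If $\phi$ preserves the class of a free factor $A$, then the laminations of $\phi|A\in\Out(A)$ are those of $\phi$ carried by $A$, with the same values of $\PF$. If $\phi$ fixes a splitting, then its vertex groups carry $\Lc(\phi)$.

\begin{thm}[{\cite[Theorems 1.1, 1.2 and Corollary 1.3]{HM19}}]\label{thm: HM lox}
An element $\phi$ is loxodromic on $\Sc$ if some member of $\Lc(\phi)$ fills, and has bounded orbits otherwise. It has a periodic vertex if and only if a proper free factor system carries all of $\Lc(\phi)$. Fixed points of loxodromic elements correspond equivariantly to filling laminations, and two loxodromic elements sharing one fixed point share both. For every $\Lambda$, the dual $\Lambda^*$ depends only on $\Lambda$.
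\end{thm}

Let $\IA$ be the kernel of the action of $\Out(F)$ on $H_1(F;\Z/3)$.

\begin{thm}[{\cite[Theorems II.3.1, II.4.1, F and Remark III.1.3]{HM20}}]\label{thm: HM sub}
Let $\phi\in\IA$.
\begin{enumerate}
\item Every $\phi$-periodic conjugacy class of elements or of free factors is fixed.
\item Suppose $\phi$ fixes no splitting, and let $\Fc$ be a maximal proper $\phi$-invariant free factor system. Then exactly one $\Lambda\in\Lc(\phi)$ is not carried by $\Fc$. Under a suitable power of $\phi$, every conjugacy class not carried by $\Fc$ is weakly attracted to $\Lambda$, except for the powers of at most one periodic class $\rho$.
\end{enumerate}
\end{thm}

A one-edge splitting is determined by its vertex groups, so an element of $\IA$ with a periodic vertex in $\Sc$ has a fixed one.

\begin{thm}[\cite{GL15}]\label{thm: McCool}
Call the group of outer automorphisms fixing each member of a set of conjugacy classes a \emph{McCool group}. Strictly decreasing chains of McCool groups have bounded length.
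\end{thm}

\section{Overlapping axes}\label{sec: overlap}

\subsection{Shadows}
Let $e$ be an oriented edge of a splitting $S$, and let $s$ be a vertex. The elements $x\in F$ with $xs$ in front of $e$ accumulate on a clopen set $U(e)\subset\partial F$. It does not depend on $s$ and is unchanged by collapsing other edges. We have $U(e')\subsetneq U(e)$ exactly when $e'$ lies in front of $e$ and points away from it. We identify $e$ with $U(e)$, so that $f\in\Aut(F)$ carries edges and segments of $S$ to those of a splitting $fS$.

\begin{defn}
Let $J$ be an oriented segment in a splitting, starting in the edge $e_1$ and ending in the edge $e_2$. Its \emph{shadow} $J[S]$ in a splitting $S$ is the segment formed by the edges $e$ of $S$ with $U(e_1)\supset U(e)\supset U(e_2)$. We say $S$ \emph{sees} $J$ if $J[S]\ne\emptyset$.
\end{defn}

The following properties come from comparing inclusions.
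\begin{enumerate}
\item[(S1)] $(fJ)[fS]=f(J[S])$, and $J[S]=J$ if $J$ is an edge path in $S$.
\item[(S2)] If $I\subset J$ or $I\subset J[S]$, then $I[S']\subset J[S']$ for all $S'$.
\item[(S3)] Subpaths of $J$ without common edges have shadows without common edges, in the same order. If $I_1,I_2,I_3$ are such subpaths, in order, and $S$ sees $I_1$ and $I_3$, then $I_2[S']\subset(J[S])[S']$.
\item[(S4)] If $J=I_1\cup I_2$ and $S$ sees $I_1\cap I_2$, then $J[S]=I_1[S]\cup I_2[S]$.
\end{enumerate}
Part (3) of the next lemma is a form of the observation of Bestvina--Feighn \cite{BF14b} that illegal turns persist backwards along greedy folding paths.

\begin{lemma}\label{lemma: folding}
Let $\pi\colon Z\to S$ be a folding map with Skora path $Z_t$.
\begin{enumerate}
\item If $I\subset Z$ is legal, then $I[S]$ contains the points of $\pi(I)$ farther than $\vol(Z)$ from its ends.
\item $Z$ sees every segment of $S$ longer than $2\vol(Z)$.
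\item $Z$ sees every segment of $Z_t$ that is not legal for $Z_t\to S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By bounded backtracking, the half-trees beyond the two ends of $I$ map to opposite sides of such a point.

(2) Take the preimages of the half-trees beyond the two ends of the segment. By bounded backtracking their convex hulls are a positive distance apart. An edge between them lies in the shadow.

(3) Choose distinct points $a,b$ near an illegal turn, one in each of its edges, with the same image $y\in S$. Lift them to $\tilde a,\tilde b\in Z$. As $\tilde a\not\sim_t\tilde b$, some $z\in[\tilde a,\tilde b]$ interior to an edge has $d(\pi z,y)>t$. A segment between two lifts of $a$ maps into the $t$-ball about $y$, so it misses $z$. The same holds for $b$. Thus $z$ separates all lifts of $a$ from all lifts of $b$. The side of $z$ containing $\tilde b$ therefore maps into the side of $a$ containing $b$, and symmetrically. So the edge through $z$ lies in $[a,b][Z]$.
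\end{proof}

\subsection{Tiles}\label{subsec: tiles}
Let $\phi\in\IA$ fix no splitting, and let $\Fc$ and $\Lambda$ be as in Theorem \ref{thm: HM sub}(2). There are a splitting $T$ with vertex groups $\Fc$ and a train track map $\gamma\colon T\to T$ taking vertices to vertices \cite{BH92,FM15}; see also \cite{HM25}. This means that $\gamma(xy)=g(x)\gamma(y)$ for a representative $g\in\Aut(F)$ of $\phi$, and that all iterates of $\gamma$ are injective on edges. The transition matrix is primitive and expanding, by Theorem \ref{thm: HM sub}(1) and the maximality of $\Fc$. After passing to a bounded power, the image of each edge crosses each orbit of edges at least ten times.

Metrize $T$ with volume one so that $\gamma$ stretches edges by a constant $\lambda\ge10$. A \emph{$k$-tile}, or tile of \emph{level} $k$, is the image of an edge under $\gamma^k$. Its length lies between $10\lambda^{k-1}$ and $\lambda^k$. Put $T_k=\phi^kT$, scaled to volume $\lambda^k$. Then $\gamma$ gives folding maps $T_{k+1}\to T_k$, and the $k$-tiles are the images in $T_0=T$ of the edges of $T_k$.

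Fix an edge $e$, and choose $g$ so that $e\subset\gamma(e)$. For a path $J\subset T$, let $\Ret(J)$ be the subgroup generated by the $x\in F$ such that $J$ and $xJ$ share an edge. Let $H=\bigcup_k\Ret(\gamma^ke)$, and let $B$ be the smallest free factor containing $H$.

Fix $x_0\in F$ carrying one edge of $\gamma(e)$ to another with the same orientation. All iterates of $\gamma$ are injective on its axis, so the axis of $g^k(x_0)$ is a concatenation of $k$-tiles. By Theorem \ref{thm: HM sub}(2), $x_0$ is attracted to $\Lambda$. Hence $B$ carries $\Lambda$, and a generic leaf of $\Lambda$ contains tiles of every level.

The next lemma is close to the study of filling paths by Handel--Mosher \cite{HM25}.

\begin{lemma}\label{lemma: returns}
\leavevmode
\begin{enumerate}
\item $g(B)=B$, and $B$ is the smallest free factor containing $\Ret(\gamma^ne)$.
\item $Y_0=H\cdot\bigcup_k\gamma^k(e)$ is a subtree with stabilizer $H$, whose translates cover $T$ and have no edges in common. If $v\in Y_0$ lies in another translate, then its stabilizer $F_v$ meets $H$ nontrivially.
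\item If $B\ne F$, then there is a splitting $S_B$, whose nontrivial vertex groups are the conjugates of $B$, that has a common refinement with each $T_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $B_k$ be the smallest free factor containing $\Ret(\gamma^ke)$. Both $B_k$ and $g(B_k)$ lie in $B_{k+1}$. Comparing ranks, $B_k=g(B_k)=B_{k+1}$ for some $1\le k\le n$. Each edge of $\gamma^{k+1}(e)$ is a translate of an edge of $\gamma^k(e)$, necessarily by an element of $B_{k+1}$. So $\gamma$ maps $B_k\cdot\gamma^k(e)$ into itself, and this set contains every $\gamma^j(e)$. An element carrying one of its edges to another lies in $B_k$. Hence $B=B_k$.

(2) The first sentence follows from the definition of $H$. Form the \emph{skeleton} of this covering: the bipartite incidence graph of the translates of $Y_0$ and the points lying in more than one translate. It is a minimal $F$-tree \cite[Section 4]{Gui04} in which $H$ and $\Fc$ are elliptic. If an edge had trivial stabilizer, the smallest free factor system carrying $B$ and $\Fc$ would be proper. It is $\phi$-invariant and carries $x_0$, which contradicts the maximality of $\Fc$.

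(3) Let $Y$ be the component of $B\cdot Y_0$ containing $Y_0$. Its translates again cover $T$ without common edges, and $H\le\Stab(Y)\le B$. In the skeleton $\Sigma$ of this covering, the edge $(xY,v)$ has stabilizer $xBx^{-1}\cap F_v$, which is nontrivial by (2).

Take a splitting $S_0$ with one orbit of vertices and vertex group $B$. Blow up each point $v$ of $\Sigma$ to $S_0|F_v$, attaching each edge of $\Sigma$ at the point fixed by its stabilizer. Distinct translates $xY$ through $v$ have distinct cosets $xB$, so they are attached at distinct points. Collapsing the edges of $\Sigma$ gives a splitting $S_B$ in which $\Stab(Y)$ is a vertex group, and every vertex group is conjugate into $B$. Thus $\Stab(Y)$ is a free factor, and it equals $B$.

The vertices of $\Sigma$ can now be identified with the conjugates of $B$ and the groups $F_v$ not contained in one. Vertices of opposite types are adjacent when the groups meet nontrivially. So $\Sigma$ is $\phi$-invariant, and each $T_k$ arises from it by blowing up the vertices of the first type and collapsing its edges. Blowing up both types gives the common refinement.
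\end{proof}

\subsection{Heights}
If $B\ne F$, then $\phi$ has bounded orbits by Lemma \ref{lemma: returns}(3). For the rest of this section assume $B=F$, as is the case when $\phi$ is loxodromic. After a further bounded power, $\Ret(J)$ lies in no proper free factor for any $1$-tile $J$. We then call $\phi$ \emph{normalized}.

The \emph{height} $h(S)$ is the least $k\ge0$ such that $S$ sees every $k$-tile. If $S$ sees one $k$-tile, then $h(S)\le k+1$. Part (2) below is an analog of the nesting lemma of Masur--Minsky \cite{MM99}.

\begin{lemma}\label{lemma: height}
\leavevmode
\begin{enumerate}
\item If $h(S)\le k$, then the shadow in $S$ of each $(k+1)$-tile meets every orbit of edges.
\item $|h(S)-h(S')|\le d(S,S')$.
\item If $g^k(x_0)$ translates by no more edges in $S$ than $x_0$ does in $T$, then $h(S)\ge k$.
\item $k\le h(T_k)\le k+1$ for $k\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
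(1) Write the tile as $\gamma^k(J)$ for a $1$-tile $J$, and let $I$ be its shadow. Each generator of $g^k(\Ret(J))$ carries a $k$-tile in $\gamma^k(J)$ to another, and hence an edge of $I$ to another. If $I$ missed an orbit of edges, collapse all other orbits. Then $g^k(\Ret(J))$ would fix the image of $I$, and so lie in a proper free factor.

(2) If $S'$ is a collapse of $S$, then $h(S)\le h(S')\le h(S)+1$ by (1).

(3) If $x_0$ translates by $m$ edges, a period of $g^k(x_0)$ in $T$ consists of at least $10m$ tiles of level $k-1$. If $h(S)<k$, their shadows give at least $10m$ edges per period in $S$.

(4) Use (3) and Lemma \ref{lemma: folding}(2).
\end{proof}

So $\tau(\phi)\ge1$ for normalized $\phi$. This recovers the uniform lower bound on positive translation lengths in \cite{HM25}, which we use freely. The $T_k$ lie on a folding line, so they are boundedly close to the axis of $\phi$.

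\begin{lemma}\label{lemma: wall}
If $S''$ lies on a geodesic from $S$ to $S'$, then $h(S'')\ge\min\{h(S),h(S')\}-c$.
\end{lemma}
\begin{proof}
Moving a bounded distance, assume that $S$ is a rose and $S'$ is a marked graph. Sending a vertex of $S$ to the axis of a petal gives a folding map $S\to S'$. By Theorem \ref{thm: hyperbolic} we may assume that $S''$ lies on its Skora path. Let $J$ be a tile of level $h(S'')+2$. By Lemma \ref{lemma: height}(1), $J[S'']$ has length at least $10\vol(S'')$. If it is legal, then $S'$ sees it by Lemma \ref{lemma: folding}(1). Otherwise $S$ sees it by Lemma \ref{lemma: folding}(3). By (S2), one of them sees $J$.
\end{proof}

\begin{lemma}\label{lemma: language}
For each $R$ there is $c$ such that the following holds. Let $f\in\Aut(F)$ move $T_0$ and $T_N$ by at most $R$, and let $k\le N-2c$. Let $J$ be a $k$-tile and $J'$ a $(k+c)$-tile. Then $(fJ')[T_0]$ contains a translate of $J$, and $(fJ)[T_0]$ lies in a translate of $J'$.
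\end{lemma}
\begin{proof}
Let $Z_t$ be the Skora path of $T_N\to T_0$. By hyperbolicity, $f$ moves each $Z_t$ a bounded distance. For a large bounded $c_0$, choose $Z=Z_t$ with $|h(Z)-k-c_0|\le2$. Then $Z$ fails to see some $(k+c_0-3)$-tile, so $\vol(Z)\ge\lambda^{k+c_0-4}$ by Lemma \ref{lemma: folding}(2). The images of the vertices of $T_N$ cut the edges of $Z$ into boundedly many orbits of pieces, and each piece lifts into an edge of $T_N$. For $c_0$ large, one piece is longer than $2\lambda^{k+1}$. Its image in $T_0$ contains a $(k+1)$-tile, and hence a translate of $J$.

Take $c$ much larger than $c_0$. By Lemma \ref{lemma: height}(1) for $f^{-1}Z$, the path $I=(fJ')[Z]$ contains ten consecutive subpaths that each meet every orbit of edges. Since $h(f^{-1}T_N)\ge N-R>k+c+1$, the splitting $T_N$ does not see $fJ'$. So $I$ is legal by Lemma \ref{lemma: folding}(3). By Lemma \ref{lemma: folding}(1), the shadow $I[T_0]\subset(fJ')[T_0]$ contains the image of a translate of the long piece. This proves the first claim. The second follows from the first for $f^{-1}$, by (S1) and (S2).
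\end{proof}

\subsection{Elements with bounded orbits}
An element with bounded orbits need not have a periodic vertex. It does if it almost fixes a long segment.

\begin{lemma}\label{lemma: fixed splitting}
For each $R$ there is $L$ such that, if $\theta\in\IA$ has bounded orbits and moves two splittings at distance at least $L$ by at most $R$, then $\theta$ fixes a splitting.
\end{lemma}
\begin{proof}
Suppose that a $\theta$-invariant free factor system $\Ec$ is elliptic in two distant splittings $S,S'$ that $\theta$ moves boundedly. We start with $\Ec=\emptyset$. If $\Ec$ carries $\Lc(\theta)$, we are done by Theorem \ref{thm: HM lox}. Otherwise let $A$ be the support of a lamination it does not carry. We will find splittings boundedly close to $S$ and $S'$ in which both $\Ec$ and $A$ are elliptic. We can then replace $\Ec$ by the smallest system carrying both, and this can happen only boundedly often.

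Fix a large bounded $j$, and let $\tau'$ be the translation length of $\theta^j$ on $\Sc_\Ec$. Let $Q,Q'$ be midpoints of geodesics $[S,\theta^jS]$ and $[S',\theta^jS']$ in $\Sc_\Ec$. In $\Sc$ they are boundedly close to $S$ and $S'$. In $\Sc_\Ec$ they are moved by $\theta^j$ at most $\tau'+c_0$, where $c_0$ depends only on the hyperbolicity constant.

Suppose $\tau'>c_0$. Then, for $c_0$ large, $Q$ and $Q'$ are close to the axis of $\theta$ in $\Sc_\Ec$. The translates of $[Q,Q']$ under a high power of $\theta$ follow each other along this axis, and each makes large progress in $\Sc$. As the axis is an unparametrized quasigeodesic of $\Sc$, this contradicts the boundedness of orbits.

So $Q$ is joined to $\theta^jQ$ by a path of length at most $2c_0$ in $\Sc_\Ec$. If $A$ were elliptic nowhere on this path, restricting to $A$ would give $j\,\tau(\theta|A)\le2c_0$. But $\theta|A$ is loxodromic on $\Sc(A)$, so this fails for large bounded $j$. The same argument applies to $Q'$.
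\end{proof}

The next lemma is the central step.

\begin{lemma}\label{lemma: marker}
Let $\theta\in\Out(F)$ fix a splitting $S$ and move $T_0$ and $T_N$ by at most $R$. Suppose that $T_0$ lies within $R$ of $[S,T_N]$ and that $N$ is large. Then $a=h(S)$ is bounded. Moreover, for $a<b\le N-c$, some automorphism representing a positive power of $\theta$ fixes $(\gamma^be)[S]$ pointwise. This automorphism is the identity on $g^a(\Ret(\gamma^{b-a}e))$.
\end{lemma}
\begin{proof}
Representatives of powers of $\theta$ act on $S$ by simplicial automorphisms. Two representatives of the same power that agree on an edge are equal. Put $w=(\gamma^be)[S]$. Each generator of $g^a(\Ret(\gamma^{b-a}e))$ carries an edge of $w$ to another, so it commutes with any representative fixing $w$. Thus the last claim follows from the preceding one. As the tiles $\gamma^be$ are nested, we may assume that $b$ exceeds any given bounded number.

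\emph{Step 1: images of $w$ meet tiles.} Lemma \ref{lemma: wall} bounds $a$. The splitting $T_a$ is close to $[S,T_N]$, and $d(S,\theta^mT_a)=d(S,T_a)$ for all $m\in\Z$. So $T_a$ is close to $[\theta^mT_a,T_N]$, and Lemma \ref{lemma: wall} bounds $h(\theta^mT_a)$ independently of $m$.

Let $W$ be the image of $w$ under a representative of any power of $\theta$. By (S3) and Lemma \ref{lemma: height}(1), $W[T_a]$ contains ten consecutive subpaths that each meet every orbit of edges. Suppose that the edges of $W$ separate the ends of a legal line of $T_k$, with $k\ge a$. Then $W[T_a]$ lies on the image of this line in $T_a$. By Lemma \ref{lemma: folding}(1), $W[T_0]$ contains one of the $a$-tiles of the line. Hence
\begin{equation}\label{eqn: meets}
W\text{ contains the nonempty shadow of an $a$-tile of this line.}
\end{equation}

\emph{Step 2: finding a junction.} Let $L_k$ be the set of edge paths in $S$ contained in the shadow of a $k$-tile. It is finite modulo $F$. Let $s_k$ be the largest number of edges in a member of $L_k$. The shadow of any $(k+1)$-tile has at least $10s_k$ edges. By Lemma \ref{lemma: language} and (S2), there is a bounded $c_1\ge1$ with
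$$\theta^jL_k\subset L_{k+c_1}\qquad\text{for }|j|\le12n\text{ and }k\le N-2c_1.$$
Put $D=b+5$ and let $f$ represent $\theta$. If $f^mw\in L_{D+c_1}$ for all $m\ge0$, then $w$ is periodic modulo $F$ and we are done. Otherwise some $W=f^mw$ lies in $L_{D+c_1}$ while $fW$ does not. Then $f^jW\notin L_D$ for $0\le j\le12n$.

Choose $\Omega\in L_{D+c_1+1}$ extending $W$ by at least $s_D$ edges on each side. Each $f^j\Omega$ lies in $L_{D+2c_1+1}$, so its edges separate the ends of a legal line of $T_D$. By \eqref{eqn: meets}, $f^jW$ shares an edge with the shadow $\beta_j$ of a $D$-tile of that line. It is not contained in $\beta_j$. Therefore $f^jW$ contains an endpoint of $\beta_j$, and $f^j\Omega$ contains $\beta_j$.

Orient $\beta_j$ like $f^jW$. There are at most $12n$ possibilities for the orbit of the oriented tile together with the choice of endpoint. So they agree for two indices $j<j'$. Consequently some representative $f'$ of $\theta^{j'-j}$ shifts $\beta_j$ along itself by at most $|W|\le s_b$ edges.

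\emph{Step 3: the shift is zero.} Let $i\in\{b+1,b+2\}$. Some conjugate $x_i$ of $g^i(x_0)$ carries one $i$-tile, well inside the $D$-tile of $\beta_j$, to another with the same orientation. Their shadows have more than $2s_b$ edges. So $x_if'x_i^{-1}$ and $f'$ agree on an edge, and $x_i$ commutes with $f'$.

If the shift were nonzero, $x_{b+1}$ and $x_{b+2}$ would preserve the axis of $f'$ in $S$, whose stabilizer in $F$ is cyclic. They are automorphic images of each other, so they would be equal or inverse. This is impossible, since their translation lengths in $T$ differ by the factor $\lambda$. Thus $f'$ fixes $\beta_j$, which contains a translate of $w$.
\end{proof}

\begin{prop}\label{prop: elliptic}
For each $R$ there is $N$ with the following property. Let $\phi$ be loxodromic and let $\theta\in\IA$ have bounded orbits. If a positive power of $\theta$ moves two points of the axis of $\phi$ at distance at least $N\tau(\phi)$ by at most $R$, then $\theta$ fixes both ends of the axis.
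\end{prop}
\begin{proof}
This power fixes a splitting $S$ by Lemma \ref{lemma: fixed splitting}. The projection of $S$ cuts the given segment in two. Replacing $\phi$ by its inverse if necessary, the longer part lies in the positive direction from $S$. Normalize $\phi$, and replace $T$ by a translate at the beginning of this part. Lemma \ref{lemma: marker} now applies, with $b-a$ as large as we like if $N$ is large. So a power of $\theta$ fixes the conjugacy classes of $g^i(x_0)$ for $a\le i<b$. By Theorem \ref{thm: HM sub}(1), so does $\theta$.

Let $M_j$ be the McCool group of $g^a(x_0),\dots,g^{a+j}(x_0)$. Then $M_{j+1}=M_0\cap\phi M_j\phi^{-1}$, so the sequence is constant from its first repetition. That occurs at a bounded index by Theorem \ref{thm: McCool}. Hence $\theta$ fixes the class of $g^i(x_0)$ for all $i\ge a$.

Lemma \ref{lemma: height}(3) gives $h(\theta T_i)\ge i$. By Lemma \ref{lemma: wall}, the geodesic $[T_i,\theta T_i]$ stays at distance at least $i-c$ from $T_0$. So $\theta$ fixes $\lim T_i\in\partial\Sc$. It fixes the other end by Theorem \ref{thm: HM lox}.
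\end{proof}

\subsection{Commutators}
The commutator of two elements with overlapping axes moves the overlap a bounded distance. Hyperbolicity alone does not prevent it from being loxodromic.

\begin{lemma}\label{lemma: commutator}
For each $R$ there is $L$ with the following property. Let $\phi,\psi$ be loxodromic with translation lengths at most $R$, and let $\phi$ be normalized. If their axes stay within $R$ of each other for length $L$, then $[\psi,\phi]$ has bounded orbits.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples whose overlaps run from $T_{-4M}$ to $T_{8M}$, where $M\to\infty$. We suppress the index of the sequence. All statements are meant for almost every index with respect to a nonprincipal ultrafilter. Consider the real sequences bounded by some fixed power of $\lambda$, modulo those bounded by every negative power. They form a field $\mathbb K$.

Regard each word $u$ in two letters as a word in $\phi$ and $\psi$. By hyperbolicity there is an integer $\sigma(u)$ with $d(uT_j,T_{j+\sigma(u)})\le c_0$ for $-M\le j\le5M$, where $c_0$ is independent of $u$. The function $\sigma$ is a quasimorphism. In this proof $c$ may depend on the words involved, but not on the index.

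For an edge path $I$ in a tile of level at most $3M$, let $\mu_u(I)$ be the length of $(uI)[T_0]$. By Lemma \ref{lemma: language} this shadow lies in a tile. If it contains a $k$-tile, then the same lemma for $u^{-1}$ shows that $I$ contains a $(k-c)$-tile. So $\mu_u(I)\le\lambda^c|I|$. If $I$ is cut into $I_1$ and $I_2$, apply this bound to a subpath of length about $\lambda^c$ around the cut. With (S3) and (S4) it gives
\begin{equation}\label{eqn: additive}
|\mu_u(I)-\mu_u(I_1)-\mu_u(I_2)|\le\lambda^c.
\end{equation}

Fix a $2M$-tile $J$ and put $A(u)=\mu_u(J)/|J|\in\mathbb K$, so that $A(1)=1$. For a second word $v$ let $J_v=(vJ)[T_0]$. Let $J^\circ$ be $J$ without its first and last $c$-tiles. By (S2) and (S3),
$$\mu_{uv}(J^\circ)\le\mu_u(J_v)\le\mu_{uv}(J).$$
Hence $A(uv)=\mu_u(J_v)/|J|$ in $\mathbb K$, by \eqref{eqn: additive}. The path $J_v$ consists of at most $\lambda^{M+c}$ tiles of level $M$ and at most two partial ones. Let $J_1,\dots,J_r$ represent the orbits of $M$-tiles, and let $m_i(v)$ count the translates of $J_i$ in this decomposition. Then \eqref{eqn: additive} gives
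$$A(uv)=\sum_{i=1}^r\frac{\mu_u(J_i)}{\lambda^M}\cdot\frac{\lambda^Mm_i(v)}{|J|}\qquad\text{in }\mathbb K.$$

So the functions $u\mapsto A(uv)$ span a nonzero finite-dimensional space over $\mathbb K$. The free group on our two letters acts linearly on it by right translation, and the word $z=[\psi,\phi]$ acts with determinant one. Choosing a basis and dual evaluation points, we find words $u_i,v_j$ with
\begin{equation}\label{eqn: det}
\det\big(A(u_iz^kv_j)\big)=\det\big(A(u_iv_j)\big)\ne0\qquad\text{for all }k\in\Z.
\end{equation}

On the other hand, if $(uJ)[T_0]$ contains a $(j+1)$-tile, then $T_j$ sees it, so $h(u^{-1}T_j)\le2M+1$. By Lemma \ref{lemma: height} this forces $j\le2M+\sigma(u)+c_0+1$. Thus $A(u)\le\lambda^{\sigma(u)+c_0+5}$ for every $u$. As $z$ is loxodromic with translation length bounded below, $\sigma(z^k)\to-\infty$ as $k$ tends to one of $\pm\infty$. The entries on the left of \eqref{eqn: det} then become smaller than any given power of $\lambda^{-1}$, a contradiction.
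\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: overlap}]
Pass to bounded powers, so that $\phi,\psi\in\IA$ and $\phi$ is normalized. The element $\theta=\psi\phi\psi^{-1}\phi^{-1}$ moves each point of the overlap a bounded distance, apart from boundedly many periods at each end.

Suppose $\theta$ has bounded orbits. By Proposition \ref{prop: elliptic} it fixes the ends of the axis of $\phi$, and so does $\psi\phi\psi^{-1}$. Then $\psi$ preserves this pair of points, which must be its own pair of fixed points. By Lemma \ref{lemma: commutator}, this proves the theorem whenever the translation lengths are below a given bound.

Suppose instead that $\theta$ is loxodromic. Its translation length is bounded above and below, and its axis follows most of the overlap. The case just proved applies to $\theta$ and $\phi\theta\phi^{-1}$, and to $\theta$ and $\psi\theta\psi^{-1}$. So both $\phi$ and $\psi$ preserve the pair of fixed points of $\theta$, and hence have the same fixed points.
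\end{proof}

\section{Quasimorphisms and the lamination chain}\label{sec: values}

\subsection{Stabilizers of filling laminations}
These groups are studied in \cite[Theorem 1.4]{HM19}. We need the following description.

\begin{lemma}\label{lemma: stabilizer}
Let $\phi\in\IA$ be loxodromic, with $\Fc$, $\Lambda$ and $T$ as in Subsection \ref{subsec: tiles}. Then $E=\Stab(\Lambda)\cap\IA$ preserves $\Fc$. Each $\theta\in E$ with $\PF_\Lambda(\theta)=0$ has a positive power that fixes some $T_k$.
\end{lemma}
\begin{proof}
Normalize $\phi$. Let $\theta\in E$ and let $x$ be carried by $\Fc$. As $\theta$ fixes both ends of the axis, the heights of the splittings $\phi^k\theta T_{-k}$ are bounded independently of $k$. The class $\phi^k\theta(x)$ is elliptic in this splitting, so its axis in $T$ contains no tile of higher level. Thus $\theta(x)$ is not attracted to $\Lambda$.

By Theorem \ref{thm: HM sub}(2), each component of $\theta\Fc$ is therefore carried by $\Fc$ or equals $\langle\rho\rangle$. The same holds for $\theta^{-1}$. So $\theta\Fc$ and $\Fc$ have the same noncyclic components, and each cyclic component of $\theta\Fc$ is a component of $\Fc$ or is $\langle\rho\rangle$. The orbit $E\Fc$ is then finite, and Theorem \ref{thm: HM sub}(1) gives the first claim.

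If $\PF_\Lambda(\theta)=0$, then $\theta$ has bounded orbits and moves the whole axis boundedly. It fixes a splitting $S$ by Lemma \ref{lemma: fixed splitting}. After translating $T$ past the projection of $S$, Lemma \ref{lemma: marker} applies for every $b$. The automorphisms it provides fix a common edge of $S$, so they are powers of one automorphism $f$. The fixed subgroups of the $f^{k!}$ form an ascending chain of rank at most $n$ \cite{BH92}, which stabilizes by Takahasi's theorem. So one power of $f$ fixes $g^a(H)$ pointwise. Conjugating it by $g^{-a}$, we obtain an automorphism $f'$ that preserves $\Fc$ and fixes $H$ pointwise. It remains to show that $f'T=T$.

With $Y_0$ as in Lemma \ref{lemma: returns}(2), define $T\to T$ by $xy\mapsto f'(x)y$ for $x\in F$ and $y\in Y_0$. To see that this is well defined, suppose $xy=y'$ with $y,y'\in Y_0$. If $x\in H$, then $f'(x)=x$. Otherwise $F_y$ and $F_{y'}$ meet $H$ nontrivially, so $f'$ preserves both. Then $f'(x)$ conjugates $F_y$ to $F_{y'}$, and $f'(x)y=y'$. The same construction for the inverse of $f'$ gives the inverse map.
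\end{proof}

\subsection{Restriction to free factors}
Fix a homogeneous quasimorphism $q$ on $\Out(F)$. Here $\approx$ means equality up to an error depending only on $q$. Call a proper free factor $A$ \emph{admissible} if $q$ vanishes on the transvections $y\mapsto ya$ with $a\in A$, where $F=A*\langle y\rangle*A'$.

If $q$ vanishes on $P_n$, then all proper free factors are admissible. A factor of rank at most $n-2$ is admissible for every $q$. Indeed, let $z$ be a basis element of $A'$. Then $y\mapsto ya^k$ is the product of $y\mapsto ya^kz$ and $y\mapsto yz^{-1}$, and both are conjugate to $y\mapsto yz$. So $q$ is bounded on the powers of $y\mapsto ya$.

For $\alpha\in\Aut(A)$, let $\alpha*\id$ be its extension by the identity on a complementary factor. If $\alpha$ is inner, then $\alpha*\id$ is a product in $\Out(F)$ of at most $2n$ transvections by elements of $A$. So for admissible $A$, the function $\alpha\mapsto q(\alpha*\id)$ descends to a homogeneous quasimorphism $q_A$ on $\Out(A)$. It does not depend on the complement. Every proper free factor $C$ of $A$ is admissible for $q_A$, and $(q_A)_C=q_C$.

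For marked graphs $X,X'$, choose $\alpha,\alpha'\in\Out(F)$ carrying a fixed rose to collapses of $X,X'$, and put $q(X,X')=q(\alpha^{-1}\alpha')$. Up to $\approx$ this is well defined and invariant, and it satisfies
$$q(X,X')+q(X',X'')\approx q(X,X''),\qquad q(X,\phi^kX)\approx k\,q(\phi).$$
We abbreviate $q_A(X|A,X'|A)$ to $q_A(X,X')$.

\begin{lemma}\label{lemma: local}
Suppose that $X$ and $X'$ collapse to a splitting $S$ with admissible vertex groups. Then $q(X,X')\approx\sum_Aq_A(X,X')$, where $A$ ranges over the conjugacy classes of nontrivial vertex groups.
\end{lemma}
\begin{proof}
There are finitely many $\Out(F)$-orbits of pairs $(X,S)$. So we may assume that $X'=\beta X$, where $\beta$ fixes $S$ and acts trivially on $S/F$. Such a $\beta$ is a product of automorphisms $\alpha_A*\id$, with $\alpha_A$ representing $\beta|A$, and one twist for each end of each edge \cite[Section 2]{Lev05}. A twist is a product of boundedly many transvections by elements of a vertex group.
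\end{proof}

\begin{thm}\label{thm: formula}
There is a linear map $\hat q\colon V(F)\to\mathbb R$ such that $q(\phi)=\hat q(\ell(\phi))$ for every $\phi$ all of whose periodic proper free factors are admissible. The formula also holds for $\phi=\alpha*\id$ with $\alpha\in\Aut(A)$ and $A$ admissible.
\end{thm}
\begin{proof}
We use induction on the rank, the case of rank one being empty. For admissible $A$ we have $q_A=\hat q_A\circ\ell$ on all of $\Out(A)$. An element of $\Out(A)$ has at most one lamination filling $A$, so induction on the support shows that the image of $\ell$ spans $V(A)$. Hence the maps $\hat q_A$ are unique, and so they are compatible with inclusions and with the action of $\Out(F)$. They define $\hat q$ on all laminations with admissible support, and the last assertion follows.

Now let $\phi$ be as in the first assertion. Passing to a power, assume $\phi\in\IA$. If $\phi$ fixes a splitting, Lemma \ref{lemma: local} gives $q(\phi)=\sum_Aq_A(\phi|A)=\hat q(\ell(\phi))$. Otherwise we use the notation of Subsection \ref{subsec: tiles}.

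\emph{Suppose $B\ne F$.} Let $A$ range over the components of $\Fc$, and let $C$ range over the conjugacy classes of nontrivial intersections of these with conjugates of $B$. All these factors are $\phi$-invariant, hence admissible. On pairs of marked graphs put
$$\Delta=q-\sum_Aq_A-q_B+\sum_Cq_C.$$
If both graphs collapse to $T_k$, then Lemma \ref{lemma: local} gives $q\approx\sum q_A$ and $q_B\approx\sum q_C$. If both collapse to $S_B$, it gives $q\approx q_B$ and $\sum q_A\approx\sum q_C$. In either case $\Delta\approx0$. By Lemma \ref{lemma: returns}(3) there is a marked graph $X_k$ collapsing to both $T_k$ and $S_B$. Then
$$\Delta(X_0,\phi^kX_0)\approx\Delta(X_0,X_k)+\Delta(X_k,\phi^kX_0)\approx0.$$
Dividing by $k$ gives $q(\phi)=\sum q_A(\phi|A)+q_B(\phi|B)-\sum q_C(\phi|C)$. Each lamination of $\phi$ is carried by $\Fc$ or by $B$, and it is carried by both exactly when it is carried by some $C$. So the right side equals $\hat q(\ell(\phi))$.

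\emph{Suppose $B=F$.} Then $\phi$ is loxodromic and $\Lambda$ fills. By Lemma \ref{lemma: stabilizer}, the function $\theta\mapsto q(\theta)-\sum_{A\in\Fc}q_A(\theta|A)$ is a homogeneous quasimorphism on $E$. It vanishes on the kernel of $\PF_\Lambda$, by Lemmas \ref{lemma: stabilizer} and \ref{lemma: local}. So it is a multiple of $\PF_\Lambda$, and we define $\hat q([\Lambda])$ to be the coefficient.

Let $\psi\in E$ have $\Lambda$ as an attracting lamination. A maximal proper $\psi$-invariant system containing $\Fc$ is $E$-invariant, by Lemma \ref{lemma: stabilizer} for $\psi$, so it equals $\Fc$. Hence $\Fc$ carries all other laminations of $\psi$, and $q(\psi)=\hat q(\ell(\psi))$. This identity determines $\hat q([\Lambda])$ independently of our choices. Conjugating or inverting $\psi$ shows that it respects the relations of $V(F)$. Set $\hat q=0$ on all remaining laminations.
\end{proof}

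\section{Spectral gap of $\Out(F_n)$}\label{sec: gap}

\subsection{Subfactor projections}
Let $n\ge3$. Bestvina and Feighn \cite[Main Theorem]{BF14b} color the conjugacy classes of proper free factors equivariantly with finitely many colors. For distinct $A,A'$ of the same color, they obtain a uniformly bounded projection of $A'$ to $\Sc(A)$ by restricting to $A$ the splittings in which $A'$ is elliptic. These projections satisfy the axioms of \cite{BBF15}. We write $d_A$ for the distance between projections to $\Sc(A)$. Refine the coloring by rank, and let $G_0\le\IA$ be a finite index normal subgroup of $\Out(F)$ preserving every color.

For a color class $\Yc$ of rank at least two and any large $K$, the construction of \cite{BBF15} gives a hyperbolic graph $\mathcal C(\Yc)$ with an action of $G_0$. It contains each $\Sc(A)$, $A\in\Yc$, isometrically. Distinct such pieces have uniformly bounded projections to each other. If $d_A(A',A'')\le K$ for all other $A\in\Yc$, then $\Sc(A')$ and $\Sc(A'')$ are joined at their mutual projections by a path of bounded length. We also allow $\Yc=\{F\}$, with $\mathcal C(\Yc)=\Sc$.

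\begin{lemma}\label{lemma: bounded}
For large $K$ depending only on $n$, an element $\beta\in G_0$ has bounded orbits in $\mathcal C(\Yc)$ in each of the following cases:
\begin{enumerate}
\item $\beta$ is conjugate into $P_n$;
\item $\beta=\alpha*\id$ with $\alpha\in\Aut(A')$, where $A'\notin\Yc$ has rank at most that of $\Yc$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $\beta$ fixes a splitting $S$ with one orbit of vertices, which settles the case $\Yc=\{F\}$. Otherwise let $X$ be a marked graph collapsing to $S$. We claim that $d_A(X,\beta^kX)\le2$ for all $A\in\Yc$ and all $k$. If $A$ is not elliptic in $S$, both restrictions collapse to $S|A$. If $A$ is elliptic, we are in case (1) and $\beta|A$ is trivial.

There are finitely many $G_0$-orbits of marked graphs. So $X$ is joined by a chain of marked graphs of bounded length to a rose in which some $A_0\in\Yc$ is a subgraph. Then $d_A(X,A_0)\le c$ for all $A\ne A_0$. It follows that $d_A(A_0,\beta^kA_0)\le2c+2\le K$ whenever this is defined, and that the projection of $\beta^kA_0$ to $\Sc(A_0)$ is close to $X|A_0$. Hence the orbit of the point $X|A_0$ is bounded.
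\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{theorem: gap}]
Parts (2) and (3) follow from Theorem \ref{thm: formula} and Bavard's duality.

For (1), note that $V(F)$ has a basis with one element $[\Lambda]$ for each pair of distinct, mutually dual orbits of laminations. The coordinates of $\ell(\phi)$ lie in $\frac1m\Z$ for a bounded $m$. For each $[\Lambda']$ with nonzero coordinate, choose an automorphism $\alpha'$ of its support $A'$ with $\PF_{\Lambda'}(\alpha')=1$. Among these triples choose $(\Lambda,A,\alpha)$ to maximize first the rank of $A$, and then the translation length of $\alpha$ on $\Sc(A)$. Let $\Yc$ be the color class of $A$, and let $d$ be the index of $G_0$.

Apply Lemma \ref{lemma: counting} to the action of $G_0$ on $\mathcal C(\Yc)$, with $g=(\alpha*\id)^d$ and a large bounded $M$. Let $q_0$ be the resulting quasimorphism, and let $q$ be its transfer to $\Out(F)$. Then $D(q)$ is bounded. By Lemma \ref{lemma: bounded}(1), $q$ vanishes on $P_n$, so $q=\hat q\circ\ell$ on the whole group. By Lemma \ref{lemma: bounded}(2), $\hat q$ vanishes on all laminations whose support has smaller rank than $A$. For each of our triples with $A'$ of the same rank as $A$, we therefore have
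$$\hat q([\Lambda'])=q(\alpha'*\id)=\frac1d\sum_{t\in\Out(F)/G_0}q_0(g_t),\qquad g_t=t(\alpha'*\id)^dt^{-1}.$$

If $tA'\notin\Yc$, then $q_0(g_t)=0$ by Lemma \ref{lemma: bounded}(2). Otherwise $g_t$ has an axis in $\Sc(tA')$, with translation length at most that of $g$. Suppose a translate $\theta w$ runs along this axis. As $w$ is long and distinct pieces have bounded projections, $\theta A=tA'$. For $M$ large, Theorem \ref{theorem: overlap} in $\Sc(tA')$ shows that $\theta g\theta^{-1}$ and $g_t$ have the same fixed points. So $t\Lambda'=\theta\Lambda$ if $\theta w$ runs forwards, and $t\Lambda'=\theta\Lambda^*$ if it runs backwards.

For $\Lambda'\ne\Lambda$ neither is possible, so $\hat q([\Lambda'])=0$. For $\Lambda'=\Lambda$ the second is impossible. Then every term of the sum is nonnegative, and the term with $t=1$ is at least $1/M$. Hence $|q(\phi)|\ge1/(mdM)$, and the relative form of Bavard's duality completes the proof.
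\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: finite index}]
Let $\phi\in G_0$ grow exponentially, and let $A$ be the support of one of its laminations. Then $\phi$ preserves the class of $A$ and has an axis in $\Sc(A)\subset\mathcal C(\Yc)$. Apply Lemma \ref{lemma: counting} with $g=\phi$ and a large bounded $M$. It suffices to show that no translate $\theta w$ with $\theta\in G_0$ runs backwards along the axis.

If one did, then as above $\theta$ would preserve $A$ and exchange the ends of the axis. The restriction $\theta|A$ acts trivially on $H_1(A;\Z/3)$ and has bounded orbits, and its square moves the whole axis boundedly. By Proposition \ref{prop: elliptic}, $\theta|A$ fixes both ends, a contradiction.
\end{proof}

Theorem \ref{theorem: gap} reduces the existence of an absolute gap for $\Out(F_n)$ to the following.

\begin{quest}
Are the positive values of $\scl_{\Out(F_n)}$ bounded away from zero on the elements that preserve the conjugacy class of $F_{n-1}$ and satisfy $\ell(\phi)=0$?
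\end{quest}

\end{document}
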